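# Graded multiplicities of all maximal weights of classical affine Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim, Lee and Oh counted the multiplicities of a two-parameter family of maximal weights of affine Lie algebras. We give a positive combinatorial formula for the multiplicity, and for its Lusztig $q$-analogue, of every dominant maximal weight of every integrable highest weight module of positive level in classical affine type. The main step is a positive formula for the Kostka–Foulkes polynomials of type $B_n$ at all dominant weights. This includes the integer weights, the classical case left open by Choi–Kim–Lee and Gerber–Ion–Lecouvey–Lenart.

## 1. Previous work and new results

For a finite or affine root system and dominant weights $\lambda,\mu$, put

$$K_{\lambda\mu}(q)=\sum_{w\in W}\operatorname{sgn}(w)\,\mathcal P_q\big(w(\lambda+\rho)-\mu-\rho\big),\qquad \sum_\beta\mathcal P_q(\beta)e^\beta=\prod_{\alpha>0}(1-qe^\alpha)^{-\operatorname{mult}\alpha}. \tag{1}$$

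This is Lusztig's $q$-analogue of weight multiplicity; see [Vi] for the affine case. Its value at $q=1$ is the multiplicity of $\mu$ in the irreducible module of highest weight $\lambda$. A weight $\eta$ of an affine module $V(\Lambda)$ is *maximal* if $\eta+\delta$ is not a weight.

**Known results on maximal weights.** The main theorem of Kim–Lee–Oh [KLO] treats, at each level $k\ge2$, a family of "staircase" pairs $(\Lambda,\eta)$ indexed by two integers. It shows that $K_{\Lambda\eta}(1)$ is a weight multiplicity of type $B_n$ or $D_n$, and equals the number of rigid or spin rigid tableaux. In type $B_n$, with ${}_s\mathfrak B^{(k)}_m$ the set of rigid tableaux,

$$|{}_s\mathfrak B^{(k)}_m|=K_{\mu^{(s)}\mu^{(m)}}(1),\qquad \mu^{(m)}:=\big((\tfrac k2)^{n-m},(\tfrac k2-1)^m\big). \tag{2}$$

Other special families are treated in [TW, JM]. The number of dominant maximal weights is found in [KOO].

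**Known results on $q$-analogues.** In finite type $A$ there is the charge formula [LS]. Jang and Kwon [JK] treat $\mu=0$ in the orthogonal types. Choi, Kim and Lee [CKL] give positive formulas in type $C$ and for spin weights in type $B$. Gerber, Ion, Lecouvey and Lenart [GILL] treat types $C$ and $D$. Their type $B$ results concern unequal parameters, namely $(q,q^2)$ for spin weights and $(-q,q^2)$ for integer weights. These works do not give (1) for general integer weights of type $B$.

**What is new.**

* Theorem 1(B) is a positive formula for (1) in type $B_n$, for all dominant $\lambda,\mu$.
* Theorem 2 gives a positive formula for $K_{\Lambda\eta}(q)$ for all classical affine types, all $\Lambda$ of positive level and all dominant maximal $\eta$. It includes the weights for which $\Lambda-\eta$ involves every simple root, to which the finite-type reduction of [KLO] does not apply.
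* Corollary 3 refines the count (2) by a major index on words.

Theorem 1(C) is a path form of a known result, and Theorem 1(D) overlaps with [GILL]. We prove them as well, since Theorem 2 needs type $D$ weights whose last coordinates have either sign.

## 2. Statements

### 2.1. Paths

Work in $\mathbb R^r\oplus\mathbb R\delta$, with the Euclidean form on $\mathbb R^r$ and with $\delta$ in the radical. Write $x=\bar x+\deg(x)\delta$.

For $x\in\mathbb R^r$, let $x^+$ be the decreasing rearrangement of $(|x_1|,\dots,|x_r|)$. Let $\sigma$ change the sign of the last coordinate $x_r$. Put

$$\operatorname{neg}(x)=\sum_j\max(0,-x_j),\qquad \omega=(\tfrac12,\dots,\tfrac12),\qquad (z;q)=\prod_{j\ge0}(1-zq^j).$$

We use four auxiliary affine root systems. Each has the simple roots $\alpha_i=\epsilon_i-\epsilon_{i+1}$ for $1\le i<r$, and the real roots $\pm\epsilon_i\pm\epsilon_j+\mathbb Z\delta$ for $i\neq j$. The remaining data, and a function $\phi_R$ used later, are as follows.

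| $R$ | $\alpha_0$ | $\alpha_r$ | other real roots | $\phi_R(z)$ |
|---|---|---|---|---|
| $\mathsf O_{2r+1}$, $r\ge1$ | $\delta-2\epsilon_1$ | $\epsilon_r$ | $\pm\epsilon_i+\mathbb Z\delta$, $\pm2\epsilon_i+(2\mathbb Z+1)\delta$ | $(z;q)(qz^2;q^2)$ |
| $\mathsf O_{2r}$, $r\ge2$ | $\delta-2\epsilon_1$ | $\epsilon_{r-1}+\epsilon_r$ | $\pm2\epsilon_i+(2\mathbb Z+1)\delta$ | $(qz^2;q^2)$ |
| $\mathsf S_{2r}$, $r\ge2$ | $\delta-\epsilon_1-\epsilon_2$ | $2\epsilon_r$ | $\pm2\epsilon_i+2\mathbb Z\delta$ | $(z^2;q^2)$ |
| $\mathsf U_{2r}$, $r\ge1$ | $\delta-2\epsilon_1$ | $2\epsilon_r$ | $\pm2\epsilon_i+\mathbb Z\delta$ | $(z^2;q)$ |

Here $\mathsf O_k$ and $\mathsf S_k$ have type $A_{k-1}^{(2)}$, and $\mathsf U_{2r}$ has type $C_r^{(1)}$. The roots of degree zero form a finite system $R_0$ with simple roots $\alpha_1,\dots,\alpha_r$. A vector in $\mathbb R^r$ is called *dominant* if it is dominant for $R_0$.

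Let $\nu\in\mathbb Z^r$ be a partition and $\Omega$ its set of signed permutations. Order $\Omega+\mathbb Z\delta$ by the relations $\xi\prec s_\beta\xi$, where $\beta$ is a positive real root and $(\xi,\beta^\vee)<0$. Each relation adds a positive multiple of $\beta$, so intervals are finite.

Label a cover $\xi\prec s_\beta\xi$ by $|(\xi,\beta^\vee)|$. Write $\xi\preceq_t\xi'$ if there is a possibly empty chain of covers from $\xi$ to $\xi'$ whose labels $l$ all satisfy $tl\in\mathbb Z$.

A *Lakshmibai–Seshadri (LS) path* of shape $\nu$ is a piecewise linear path $\pi$ on $[0,1]$, starting at $0$ and with velocities in $\Omega+\mathbb Z\delta$, such that

$$\pi'(t-)\preceq_t\pi'(t+)\qquad(0<t<1).$$

Call it *tight* if $\pi'(t-)\not\preceq_t\pi'(t+)-d\delta$ for all $t$ and all integers $d>0$. Thus the degree of the velocity rises as little as possible at each corner.

Let $\mathcal T_\nu$ be the set of tight LS paths. Write $\iota(\pi)$ for the initial velocity, and define the *charge* by $c(\pi)=\deg\pi(1)$.

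### 2.2. Finite type

Let $\lambda,\mu$ be dominant weights of $B_n$, $C_n$ ($n\ge1$) or $D_n$ ($n\ge2$), in the usual coordinates. Assume that $\lambda-\mu$ is in the root lattice, since otherwise $K_{\lambda\mu}=0$.

Choose any integer $k\ge\max(3,2\lambda_1,2\mu_1)$ with $k\equiv2\lambda_1\pmod 2$, and let $r=\lfloor k/2\rfloor$. Define partitions $\kappa,\nu$ by

$$\kappa_j=\#\{i:|\lambda_i|\le k/2-j\},\qquad \nu_j=\#\{i:|\mu_i|\le k/2-j\}\qquad(1\le j\le r).$$

**Theorem 1.** We have $K_{\lambda\mu}(q)=\sum_\pi q^{c(\pi)}$, summed over the following finite set of paths $\pi\in\mathcal T_\nu$.

**(B)** In type $B_n$ use $R=\mathsf O_k$. Require that $\deg\iota(\pi)=\operatorname{neg}\big(\overline{\iota(\pi)}\big)$, that $\omega+\bar\pi(t)$ is dominant for all $t$, and that $(\omega+\bar\pi(1))^+=\omega+\kappa$.

**(C)** In type $C_n$ use $R=\mathsf S_k$. Require that $\deg\iota(\pi)=0$, that $\bar\pi(t)$ is dominant for all $t$, and that $\bar\pi(1)^+=\kappa$.

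**(D)** In type $D_n$ use $R=\mathsf O_k$ and the conditions of (C). If $k$ is even, keep one path from each $\sigma$-orbit, and discard the $\sigma$-fixed paths when $\lambda_n\mu_n<0$.

### 2.3. Affine type

Let $\mathfrak g$ be of classical affine type, with $\delta=\sum_{j=0}^n a_j\alpha_j$. Number the nodes as in [Kac], but reverse the numbering for $A_{2n}^{(2)}$. Every $a_j$ is $1$ or $2$.

Deleting a node $i$ with $a_i=2$ leaves an algebra $\mathfrak l_1$ on the nodes $j<i$ and an algebra $\mathfrak l_2$ on the nodes $j>i$:

| $\mathfrak g$ | $B_n^{(1)}$ | $C_n^{(1)}$ | $D_n^{(1)}$ | $A_{2n-1}^{(2)}$ | $A_{2n}^{(2)}$ |
|---|---|---|---|---|---|
| range of $i$ | $[2,n]$ | $[1,n-1]$ | $[2,n-2]$ | $[2,n-1]$ | $[1,n]$ |
| $\mathfrak l_1,\mathfrak l_2$ | $D_i,B_{n-i}$ | $C_i,C_{n-i}$ | $D_i,D_{n-i}$ | $D_i,C_{n-i}$ | $C_i,B_{n-i}$ |

Given dominant $\Lambda,\eta$, let $\lambda^j,\mu^j$ be their restrictions to $\mathfrak l_j$. Let $V_j$ be the vector representation of $\mathfrak l_j$. The module $L(\lambda^j)\otimes V_j$ is multiplicity free. Its highest weights $\tau$ are the dominant ones among the $\lambda^j\pm\epsilon_p$, together with $\lambda^j$ itself in type $B$ if its last coordinate is nonzero. Put

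$$S_j=\sum_\tau K_{\tau\mu^j}(q)=T_j+S_j^\circ,$$

where $T_j$ is the term with $\tau=\lambda^j+\epsilon_1$ and $S_j^\circ$ is the sum of the other terms. If $\mathfrak l_2=0$, put $S_2=T_2=1$ and $S_2^\circ=0$.

**Theorem 2.** Let $\Lambda$ be dominant integral of positive level, and let $\eta=\Lambda-\sum c_j\alpha_j$ be a dominant maximal weight of $V(\Lambda)$.

**(a)** If $c_i=0$ for some $i$, then $K_{\Lambda\eta}(q)$ is the product, over the components of the diagram without $i$, of the polynomials (1) of the restricted weights.

**(b)** Otherwise there is a smallest $i$ with $a_i=2$ and $c_i=1$. For this $i$,

$$K_{\Lambda\eta}(q)=\begin{cases}qS_1S_2&\text{if }\Lambda(\alpha_i^\vee)>0,\\[2pt] K_{(\lambda^1_1,\lambda^1),(\lambda^1_1-1,\mu^1)}(q)\,T_2+qS_1S_2^\circ&\text{if }\Lambda(\alpha_i^\vee)=0.\end{cases}$$

The two weights in the second line are dominant weights of $C_{i+1}$ or $D_{i+1}$, according to the type of $\mathfrak l_1$.

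These expressions contain no subtraction. With Theorem 1, and [LS] in type $A$, they express every $K_{\Lambda\eta}(q)$ as the generating function of an explicit finite set.

## 3. Root operators

For a path $\pi$ put $h_i(t)=(\pi(t),\alpha_i^\vee)$. We use the following results of Littelmann [Li, §§2, 4]. They hold for LS paths of any integral shape, dominant or not.

The endpoint of an LS path differs from its initial velocity by an element of the root lattice. All local minima of $h_i$ are integers. The set of LS paths is stable under the root operators $e_i,f_i$.

The operator $f_i$ is defined when $h_i(1)\ge\min h_i+1$. It applies $s_i$ to the velocities between the last time $h_i$ is minimal and the first later time it equals $\min h_i+1$. Its partial inverse $e_i$ likewise reflects the velocities on an interval determined by $h_i$.

The paths therefore split into $i$-strings $\pi_0,\dots,\pi_l$, where $\pi_j=f_i^j\pi_0$. On $\pi_j$ we have $\min h_i=-j$ and $h_i(1)=l-2j$. Let $t_j$ be the last time this minimum is attained. The description of $f_i$ gives

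$$t_0<t_1<\dots<t_l,\qquad \pi_{j'}=\pi_j\ \text{ on }[0,t_j]\ \text{ for }j'\ge j. \tag{3}$$

Call a set of paths with velocities in $\Omega+\mathbb Z\delta$ *admissible* if it has the following properties.

1. Endpoints lie in $\mathbb Z^r+\mathbb Z\delta$, local minima of all $h_i$ are integers, and the set is stable under root operators.
2. It is stable under $\pi(t)\mapsto\pi(t)\pm t\delta$, and only finitely many members have a given initial velocity.
3. It contains all straight paths, and no other path with straight projection $\bar\pi$.

Tight paths are a version of the distinguished lifts of Naito and Sagaki [NS], who related their degree to the energy function. We prove the properties we need directly.

**Lemma 1.** The set $\mathcal T_\nu$ is admissible. For $R=\mathsf O_{2r}$ it is $\sigma$-stable. If in addition $\nu_r=0$, its $\sigma$-fixed paths form an admissible set for $\mathsf U_{2r-2}$, of shape $(\nu_1,\dots,\nu_{r-1})$.

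*Proof.* We first show that an LS path $\pi$ is tight if and only if every function $F$ for which $\pi+F\delta$ is an LS path is convex. If $\pi+F\delta$ is LS and $F'$ jumps by $d$ at $t$, then $\pi'(t-)\preceq_t\pi'(t+)+d\delta$. So tightness gives $d\ge0$. Conversely, if tightness fails at $t$ for some $d>0$, then $F(s)=-d\max(0,s-t)$ gives an LS path and is not convex.

Root operators commute with adding $F\delta$, because $h_i$ is unchanged and $s_i\delta=\delta$. So the set of these functions $F$ is constant along strings, and root operators preserve tightness. This proves property 1.

The order and its labels are invariant under translation by $\delta$. A tight path is determined by its projection and its initial velocity. The labels are at most $2\nu_1$, so the corner times have bounded denominators and there are finitely many projections. Properties 2 and 3 follow.

For $\mathsf O_{2r}$, the map $\sigma$ is a diagram automorphism, so it preserves $\mathcal T_\nu$. A path is fixed exactly when its $r$-th coordinate vanishes identically. Then $h_{r-1}=h_r$ is its $(r-1)$-st coordinate.

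Since $\alpha_{r-1}\perp\alpha_r$, the two factors of $f_{r-1}f_r$ act on the same time interval. Their product is the root operator of $\alpha_{r-1}+\alpha_r=2\epsilon_{r-1}$, and the same holds for $e_{r-1}e_r$. The operators with $i\le r-2$ leave the $r$-th coordinate unchanged. This proves property 1 for the fixed paths. The other two properties are inherited. ∎

Fix an admissible set. Write $y^x=q^{\deg x}y^{\bar x}$, and put

$$A_\xi=\sum_{\iota(\pi)=\xi}y^{\pi(1)},\qquad \theta_if=\frac{f-s_if}{y^{\alpha_i}-1},\qquad \mathcal Df=\sum_{w\in W_0}w\Big(\frac f{\prod_{\alpha\in R_0^+}(1-y^{-\alpha})}\Big),$$

where $W_0$ is the Weyl group of $R_0$. Then $A_{\xi+\delta}=qA_\xi$. For dominant integral $\tau$, the Weyl character of $R_0$ is $\chi_\tau=\mathcal Dy^\tau$.

**Lemma 2.**

(a) If $(\xi,\alpha_i)>0$, then $\theta_iA_\xi=A_{s_i\xi}$. The sum of the $A_\xi$ over any finite $s_i$-stable set is $s_i$-invariant.

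(b) If $\varpi$ is a dominant integral weight of $R_0$, then

$$\mathcal D(y^\varpi A_\xi)=\sum_\pi q^{c(\pi)}\chi_{\varpi+\bar\pi(1)},$$

summed over the paths with $\iota(\pi)=\xi$ for which $\varpi+\bar\pi(t)$ is always dominant.

*Proof.* (a) Consider an $i$-string. If $t_0>0$, then by (3) all its paths have the same initial velocity $\xi$, and $(\xi,\alpha_i)\ge0$. If $t_0=0$, then $\xi=\iota(\pi_0)$ satisfies $(\xi,\alpha_i)>0$, and the other paths have initial velocity $s_i\xi$.

The sum over a whole string is $s_i$-invariant, so $\theta_i$ kills it. Also $\theta_iy^{\pi_0(1)}=\sum_{j\ge1}y^{\pi_j(1)}$. Both claims follow.

(b) We use Littelmann's cancellation and check that it preserves $\iota$. For $i\geq 1$ let $d_i=(\varpi+\rho_0,\alpha_i^\vee)\ge1$, where $\rho_0$ is the half sum of $R_0^+$. By integrality of minima, a path fails the dominance condition exactly when some $h_i$ with $i\ge1$ reaches $-d_i$.

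Take the first time $t^*>0$ when this happens, and the least $i$ for which it happens then. The path is some $\pi_j$ in its $i$-string, with $d_i\le j\le l$. By (3), all paths in this range agree on $[0,t^*]$.

Hence $\pi_j\mapsto\pi_{l+d_i-j}$ is an involution that preserves $t^*$, $i$ and $\iota$. It applies $s_i$ to $\varpi+\rho_0+\pi(1)$, so it changes the sign of the contribution to $\mathcal D$. The failing paths therefore contribute zero. ∎

## 4. Orthogonality

Let $\Delta=\prod_{\beta>0}(1-y^\beta)$, the product over the positive real roots. Put

$$\langle f,g\rangle=\operatorname{CT}_y(fg\Delta),$$

where CT denotes the constant term. This is a Laurent series in $q$, convergent for $0<|q|<1$.

For fixed $0<q<1$, each $s_i$ acts on holomorphic functions on $(\mathbb C^*)^r$ by permuting, inverting and rescaling variables. So it preserves constant terms. The function $\Delta_i=\Delta/(1-y^{\alpha_i})$ is $s_i$-invariant. Hence

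$$\langle\theta_if,g\rangle=\operatorname{CT}\big((s_if-f)g\Delta_i\big)=\langle f,\theta_ig\rangle. \tag{4}$$

**Proposition 3.** If $\gamma\in\mathbb Z^r$ and $\|\gamma\|<\|\nu\|$, then $\langle A_\xi,y^\gamma\rangle=0$ for every $\xi$.

*Proof.* For $v$ in the affine Weyl group $W$, define $p_v\in\mathbb R^r$ by $\deg(vx)=\deg x+(p_v,\bar x)$. If $\beta$ and $v\beta$ are positive real roots, then $p_{vs_\beta}=p_v-\deg(v\beta)\bar\beta^\vee$. Therefore

$$\|p_{vs_\beta}\|^2=\|p_v\|^2+\frac{4\deg(\beta)\deg(v\beta)}{\|\bar\beta\|^2}\ge\|p_v\|^2.$$

So $\|p_v\|$ increases weakly in the Bruhat order.

Products of reflections in the roots $2\epsilon_j+d\delta$ and $2\epsilon_j+(d+2)\delta$ show that $W$ contains the maps $x\mapsto x-(x,p)\delta$ for all $p\in2\mathbb Z^r$. Let $w$ be this map for $p=2N\bar\xi$, where $N$ is a positive integer. Choose a reduced word $w=s_{i_l}\cdots s_{i_1}$.

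Each root $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$ is positive, while $w\beta_j=\beta_j-2N(\beta_j,\xi)\delta$ is negative. Hence $(\beta_j,\xi)>0$. Lemma 2(a) thus applies at every step and gives

$$\theta_{i_l}\cdots\theta_{i_1}A_\xi=A_{w\xi}=q^{-2N\|\nu\|^2}A_\xi.$$

By (4),

$$\langle A_\xi,y^\gamma\rangle=q^{2N\|\nu\|^2}\langle A_\xi,\theta_{i_1}\cdots\theta_{i_l}y^\gamma\rangle.$$

The exponents of $\theta_iy^x$ lie on the segment from $x$ to $s_ix$. So the exponents of $\theta_{i_1}\cdots\theta_{i_l}y^\gamma$ lie in the convex hull of the $v\gamma$ with $v\le w^{-1}$. By the first paragraph, their degrees are at least $-2N\|\nu\|\|\gamma\|$.

The order of $\langle A_\xi,y^\gamma\rangle$ at $q=0$ is therefore at least $2N\|\nu\|(\|\nu\|-\|\gamma\|)-C$, with $C$ independent of $N$. Let $N\to\infty$. ∎

For decreasing nonnegative vectors, write $\kappa\le\nu$ if $\kappa_1+\dots+\kappa_j\le\nu_1+\dots+\nu_j$ for all $j$. We use three elementary facts:

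* $x$ lies in the convex hull of $\Omega$ if and only if $x^+\le\nu$;
* $\kappa<\nu$ implies $\|\kappa\|<\|\nu\|$;
* $(x+x')^+\le x^++x'^+$.

Let $m_\nu$ be the sum of the monomials whose exponents are the signed permutations of $\nu$. Given functions $g$ and $\phi$, consider the following density on the compact torus:

$$\prod_{i<j}|g(y_iy_j)g(y_i/y_j)|^2\prod_i|\phi(y_i)|^2.$$

The *orthogonal polynomial* of index $\nu$ for $(g,\phi)$ is the unique element of $m_\nu+\operatorname{span}\{m_\kappa:\kappa<\nu\}$ that is orthogonal to all $m_\kappa$ with $\kappa<\nu$. For $g(z)=(z;q)$ we denote it by $Q_\nu[\phi]$.

The density defining $Q_\nu[\phi_R]$ is $\Delta^s=\Delta\prod_{\alpha\in R_0^+}(1-y^{-\alpha})$. Since $\Delta^s$ is $W_0$-invariant,

$$\operatorname{CT}\big(\mathcal D(f)\,h\,\Delta^s\big)=|W_0|\,\langle f,h\rangle\qquad\text{for every $W_0$-invariant }h. \tag{5}$$

The next statement is a form of the "$P=X$" theorems in [Ion, LNSSS, GILL].

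**Proposition 4.** For each admissible set in Lemma 1,

$$Q_\nu[\phi_R]=\sum_\pi q^{c(\pi)}\chi_{\bar\pi(1)},$$

summed over the paths with $\deg\iota(\pi)=0$ and $\bar\pi(t)$ always dominant.

*Proof.* Let $F=\sum_{\xi\in\Omega}A_\xi$. It is invariant under signed permutations, by Lemma 2(a) and, for $\mathsf O_{2r}$, by $\sigma$-stability. So $F=\mathcal DF$, which is the stated sum by Lemma 2(b).

Every $\bar\pi(1)$ lies in the convex hull of $\Omega$, and only straight paths reach a vertex. Hence $F$ is $m_\nu$ plus lower terms. It is orthogonal to the lower $m_\kappa$ by (5) and Proposition 3. ∎

We now come to the step that gives type $B$. We take a sum that is symmetric for one maximal parabolic subgroup of $W$, and symmetrize it for another. This resembles the parameter-shifting difference operators of Rains [Ra].

Put $u(y)=\prod_j(y_j^{1/2}+y_j^{-1/2})$. In type $D$, let $\tilde\chi_\tau$ be the sum of the characters indexed by the set $\{\tau,\sigma\tau\}$. In types $B$ and $C$, let $\tilde\chi_\tau=\chi_\tau$.

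**Proposition 5.** For $R=\mathsf O_k$,

$$u\cdot Q_\nu[(1+z)\phi_R]=\sum_\pi q^{c(\pi)}\tilde\chi_{\omega+\bar\pi(1)},$$

summed over the $\pi\in\mathcal T_\nu$ with $\deg\iota(\pi)=\operatorname{neg}(\overline{\iota(\pi)})$ and $\omega+\bar\pi(t)$ always dominant.

*Proof.* Put

$$\Omega'=\{\xi+\operatorname{neg}(\xi)\delta:\xi\in\Omega\},\qquad E=\sum_{\xi\in\Omega'}A_\xi,\qquad G=\mathcal D(y^\omega E).$$

By Lemma 2(b), the stated sum $\tilde G$ equals $G$ for odd $k$ and $G+\sigma G$ for even $k$.

*Triangularity.* Each path in the sum satisfies $(\omega+\bar\pi(1))^+\le\omega+\nu$. Suppose equality holds. Comparing squared norms gives $\|\bar\pi(1)\|=\|\nu\|$ and $(\omega,\bar\pi(1))=(\omega,\nu)$. So $\bar\pi(1)$ is a permutation of $\nu$, and by dominance it is $\nu$. Then $\pi$ is the straight path with velocity $\nu$, which has charge zero.

Thus $\tilde G$ is $m_{\omega+\nu}$ plus lower terms. Since $um_\kappa$ is $m_{\omega+\kappa}$ plus lower terms, $\tilde G/u$ is $m_\nu$ plus lower terms.

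*Orthogonality.* On the torus, $u^2=\prod_j|1+y_j|^2$. It therefore remains to show that $\operatorname{CT}(\tilde G\,m_{\omega+\kappa}\Delta^s)=0$ for $\kappa<\nu$. By (5) and the $\sigma$-invariance of $m_{\omega+\kappa}\Delta^s$, it suffices to prove

$$\langle E,y^{\omega+\gamma}\rangle=0\qquad\text{whenever }\gamma^+=\omega+\kappa\text{ with }\kappa<\nu. \tag{6}$$

The group $W'=\langle s_0,\dots,s_{r-1}\rangle$ has type $C_r$. It preserves $\Omega'$, because $s_0\xi=\xi+\xi_1(\delta-2\epsilon_1)$. By Lemma 2(a), $(1+\theta_i)E=E$ for $0\le i<r$.

By Demazure's formula [De], the product of the operators $1+\theta_i$ along a reduced word for the longest element of $W'$ is the Weyl symmetrizer $\mathcal D'$ of $W'$. So (4) gives

$$\langle E,y^{\omega+\gamma}\rangle=\langle E,\mathcal D'y^{\omega+\gamma}\rangle.$$

The half sum $\rho'$ of the positive roots of $W'$ has projection $-(1,2,\dots,r)$. Either $\mathcal D'y^{\omega+\gamma}$ is zero, or it is, up to sign, a Weyl character of $W'$ whose highest weight $\tau$ satisfies $\tau+\rho'\in W'(\omega+\gamma+\rho')$. In the second case

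$$\bar\tau^++(r,\dots,1)=\big(\gamma-(\tfrac12,\tfrac32,\dots,r-\tfrac12)\big)^+\le\omega+\kappa+(r-\tfrac12,\dots,\tfrac12)=\kappa+(r,\dots,1).$$

So $\bar\tau^+\le\kappa$. Every exponent $x$ of this character then has $\|\bar x\|\le\|\kappa\|<\|\nu\|$. Proposition 3 gives (6). ∎

## 5. Proof of Theorem 1

The use of Mimachi's identity in this section follows [GILL]. It suffices to prove the theorem for $0<q<1$.

**The dual Cauchy identity.** The Koornwinder polynomials $\mathsf K_\mu(\,\cdot\,;p_1,p_2)$ are the orthogonal polynomials for

$$g(z)=\frac{(z;p_1)}{(p_2z;p_1)},\qquad \phi(z)=\frac{(z^2;p_1)}{(az;p_1)(bz;p_1)(cz;p_1)(dz;p_1)}.$$

For a partition $\mu\subseteq(r^n)$ with conjugate $\mu'$, put $\mu^\dagger=(n-\mu'_r,\dots,n-\mu'_1)$. Mimachi's identity [Mi, Theorem 2.1] states that

$$\prod_{i\le n,\,j\le r}(x_i+x_i^{-1}-y_j-y_j^{-1})=\sum_{\mu\subseteq(r^n)}(-1)^{|\mu^\dagger|}\,\mathsf K_\mu(x;p_1,p_2)\,\mathsf K_{\mu^\dagger}(y;p_2,p_1).$$

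Let $p_1,c,d\to0$ and $p_2\to q\in[0,1)$, and let $(a,b)$ tend from the interior to any point of $[0,1]\times[-1,0]$. The densities converge almost everywhere. They stay bounded, since $|1-z|\le2|1-az|$ and $|1+z|\le2|1-bz|$ on the unit circle. The limiting Gram matrices are positive definite, so the polynomials converge. Replacing $y$ by $-y$, we obtain

$$\prod_{i,j}(x_i+x_i^{-1}+y_j+y_j^{-1})=\sum_{\mu\subseteq(r^n)}P_\mu(x)\,Q_{\mu^\dagger}[\psi](y),\qquad \psi(z)=\frac{(z^2;q)}{(-az;q)(-bz;q)}. \tag{7}$$

Here $P_\mu$ is the orthogonal polynomial for $g(z)=\frac{1-z}{1-qz}$ and $\phi(z)=\frac{1-z^2}{(1-az)(1-bz)}$.

**Hall–Littlewood polynomials.** We use the following standard facts [NR] about the Hall–Littlewood polynomials $H_\mu$ of a finite root system.

* They are unitriangular in the orbit sums.
* They are mutually orthogonal for the density $\prod_{\alpha>0}|(1-x^\alpha)/(1-qx^\alpha)|^2$.
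* At $q=0$ they are the Weyl characters, and $H_\lambda|_{q=0}=\sum_\mu K_{\lambda\mu}(q)H_\mu$.

In type $D$ we take $\lambda_n,\mu_n\ge0$ for now, without the root lattice assumption, and define $\tilde H_\mu$ in the same way as $\tilde\chi_\mu$. Consider the following table.

| row | weights | polynomial | $(a,b)$ | $\psi$ |
|---|---|---|---|---|
| 1 | $B_n$, integer | $H_\mu$ | $(q,-1)$ | $(1+z)\phi_{\mathsf O_{2r}}$ |
| 2 | $B_n$, spin | $H_\mu/u(x)$ | $(q,0)$ | $(1+z)\phi_{\mathsf O_{2r+1}}$ |
| 3 | $C_n$ | $H_\mu$ | $(\sqrt q,-\sqrt q)$ | $\phi_{\mathsf S_{2r}}$ |
| 4 | $D_n$, spin | $\tilde H_\mu/u(x)$ | $(1,0)$ | $\phi_{\mathsf O_{2r+1}}$ |
| 5 | $D_n$, integer | $\tilde H_\mu$ | $(1,-1)$ | $\phi_{\mathsf O_{2r}}$ |
| 6 | $D_n$, integer, $\mu_n>0$ | $(H_\mu-H_{\sigma\mu})/\prod_i(x_i-x_i^{-1})$ | $(0,0)$ | $\phi_{\mathsf U_{2r-2}}$ |

In each row, the listed polynomials are invariant under signed permutations and are unitriangular in the monomial symmetric functions. They are orthogonal for the Hall–Littlewood density multiplied by the squared modulus of the divisor. This product is the density of $P$ for the listed $(a,b)$.

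So the polynomial is $P_{\lfloor\mu\rfloor}$ in rows 1–5. In row 6 it is $P_{\mu-(1^n)}$, and there we use (7) with $r-1$ in place of $r$. In every row the dual index in (7) is $\nu$, with its last zero omitted in row 6. The last column follows from $(z^2;q)=(z;q)(-z;q)(qz^2;q^2)$.

The left side of (7) does not depend on $q$. Equate the right side with its value at $q=0$, expand the Weyl characters in the $H_\mu$, and compare coefficients. In each row this gives

$$Q_\nu[\psi]=\sum_\lambda M_{\lambda\mu}\;Q_{\kappa}[\psi]\big|_{q=0}, \tag{8}$$

where $\kappa$ is attached to $\lambda$ as in §2.2. The coefficient $M_{\lambda\mu}$ is

* $K_{\lambda\mu}$ in rows 1–3;
* $\sum_{\tau\in\{\lambda,\sigma\lambda\}}K_{\tau\mu}$ in rows 4 and 5;
* $K_{\lambda\mu}-K_{\sigma\lambda,\mu}$ in row 6.

By orthogonality of Weyl characters, $Q_\kappa[\psi]|_{q=0}$ equals $\tilde\chi_{\omega+\kappa}/u$ in rows 1 and 2. It equals $\tilde\chi_\kappa$ in the other rows.

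**Types B and C.** Comparing (8) with Proposition 5 proves (B). Comparing it with Proposition 4 proves (C).

**Type D.** Let $Z$ be the generating function of all paths for $\mathsf O_k$ that satisfy the conditions of (C). Rows 4 and 5, with Proposition 4, give

$$Z=K_{\lambda\mu}+K_{\sigma\lambda,\mu}. \tag{9}$$

This includes the case $\lambda_n=0$. In that case $\kappa_r>0$, and each of the two endpoints $\kappa,\sigma\kappa$ contributes $M_{\lambda\mu}=K_{\lambda\mu}$.

If $k$ is odd, exactly one of $\lambda-\mu$ and $\sigma\lambda-\mu$ lies in the root lattice. The corresponding polynomial is $Z$.

If $k$ is even, let $Z^\sigma$ be the part of $Z$ that comes from $\sigma$-fixed paths. Then

$$Z^\sigma=K_{\lambda\mu}-K_{\sigma\lambda,\mu}. \tag{10}$$

For $\lambda_n\mu_n>0$, this follows from row 6 and Proposition 4 applied to the fixed paths. For $\lambda_n\mu_n=0$, the right side vanishes by symmetry. The left side also vanishes, since $\kappa_r>0$ or $\nu_r>0$.

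By (9) and (10), $K_{\lambda\mu}=(Z+Z^\sigma)/2$, which counts all $\sigma$-orbits. Likewise $K_{\sigma\lambda,\mu}=(Z-Z^\sigma)/2$ counts the orbits of size two. For either parity of $k$, the remaining signs follow from $K_{\sigma\lambda,\sigma\mu}=K_{\lambda\mu}$. ∎

## 6. Proof of Theorem 2

At positive level, a dominant weight is a weight of $V(\Lambda)$ exactly when it is $\Lambda$ minus a sum of simple roots [Kac, Proposition 12.5]. Since $\eta+\delta$ is dominant, maximality means that $c_i<a_i$ for some $i$. So either some $c_i$ is zero, or the node in (b) exists.

Fix a node $i$. Let $\mathfrak l$ be the Levi subalgebra on the other nodes, with Weyl group $W_L$. Let $K^L$ denote the polynomials (1) for $\mathfrak l$.

For a reduced word $w=s_{j_l}\cdots s_{j_1}$, put $\beta_p=s_{j_1}\cdots s_{j_{p-1}}\alpha_{j_p}$. The coefficient of $\alpha_i$ in $\Lambda+\rho-w(\Lambda+\rho)$ is

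$$N(w)=\sum_{p:\,j_p=i}(\Lambda+\rho)(\beta_p^\vee).$$

Every summand is a positive integer. Only elements with $N(w)\le c_i$ contribute to (1). Also, $N(w)=0$ exactly when $w\in W_L$.

If $c_i=0$, then only $W_L$ and the roots of $\mathfrak l$ contribute. So $K_{\Lambda\eta}=K^L_{\Lambda\eta}$, which proves (a).

Now let $c_i=1$, and suppose $N(w)=1$. Then $w=vs_iv'$ with $v,v'\in W_L$, and $\beta=v'^{-1}\alpha_i$ satisfies $(\Lambda+\rho)(\beta^\vee)=1$. So $\beta$ is simple. Since it involves $\alpha_i$, it equals $\alpha_i$. Hence $\Lambda(\alpha_i^\vee)=0$ and $w=vv's_i$.

Conversely, if $\Lambda(\alpha_i^\vee)=0$, then $s_i(\Lambda+\rho)=\Lambda-\alpha_i+\rho$. The coset $W_Ls_i$ then contributes $-K^L_{\Lambda-\alpha_i,\eta}$.

Let $\mathfrak g_{-1}$ be the sum of the root spaces whose roots have $\alpha_i$-coefficient $-1$. It is an integrable $\mathfrak l$-module generated by the Chevalley generator of weight $-\alpha_i$, which is a highest weight vector for $\mathfrak l$. So it is irreducible.

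For $w\in W_L$, each partition counted in (1) uses exactly one root that involves $\alpha_i$. The negative of this root is a weight of $\mathfrak g_{-1}$. The Weyl character formula for $\mathfrak l$ now gives

$$K_{\Lambda\eta}=q\sum_\tau\big[L(\Lambda)\otimes\mathfrak g_{-1}:L(\tau)\big]K^L_{\tau\eta}-\mathbf 1_{\Lambda(\alpha_i^\vee)=0}\,K^L_{\Lambda-\alpha_i,\eta}, \tag{11}$$

where $L(\cdot)$ denotes irreducible $\mathfrak l$-modules. This argument applies equally to finite-dimensional $\mathfrak g$.

In each case of the table in §2.3, $-\alpha_i$ restricts to $\epsilon_1$ on each nonzero $\mathfrak l_j$. So $\mathfrak g_{-1}=V_1\boxtimes V_2$, and (11) becomes

$$K_{\Lambda\eta}=qS_1S_2-\mathbf 1_{\Lambda(\alpha_i^\vee)=0}\,T_1T_2.$$

This proves the first line of (b). For the second line, write

$$qS_1S_2-T_1T_2=(qS_1-T_1)T_2+qS_1S_2^\circ.$$

We have $\mu^1=\lambda^1+\epsilon_1-\sum_{j<i}c_j\alpha_j$. The first coordinate of the last sum is $2c_0$ if $\mathfrak l_1=C_1$, is $c_0+c_1$ if $\mathfrak l_1=D_2$, and is $c_{i-1}$ otherwise. In the last case $a_{i-1}=2$, so $c_{i-1}\ge2$ by the minimality of $i$.

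All $c_j$ are positive, so this coordinate is always at least $2$. Hence $\mu^1_1\le\lambda^1_1-1$, and the weights $(\lambda^1_1,\lambda^1)$ and $(\lambda^1_1-1,\mu^1)$ are dominant.

Their difference has coefficient $1$ at the first simple root of $C_{i+1}$ or $D_{i+1}$. The first weight vanishes on the first simple coroot. Applying (11) at this node shows that their polynomial is $qS_1-T_1$. ∎

## 7. The staircase weights

For the weights in (2), the paths become words. Let $k\ge3$ and $r=\lfloor k/2\rfloor$. Use the $k$ letters

$$1<\dots<r<0<\bar r<\dots<\bar1,$$

where $0$ is present only for odd $k$. The letters $j,0,\bar j$ stand for the steps $\epsilon_j,0,-\epsilon_j$.

For a word $w_1\cdots w_m$ put $w_0=1$. Call $j\in[0,m-1]$ a *rise* if $w_j<w_{j+1}$, or $w_jw_{j+1}=00$, or $k$ is even and $w_jw_{j+1}=\bar rr$.

**Corollary 3.** Let $\lambda$ be a dominant weight of $B_n$ with $k/2-\lambda_1\in\mathbb Z_{\ge0}$, and let $1\le m\le n$. Then

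$$K_{\lambda\mu^{(m)}}(q)=\sum_w q^{\sum_{\text{rises }j}(m-j)}.$$

The sum is over the words of length $m$ whose walk from $\omega$ stays dominant for $\mathfrak{so}_k$ and ends at a point $x$ with $x^+=\omega+\kappa$. For $\lambda=\mu^{(s)}$ we have $\kappa=s\epsilon_1$, and by (2) there are $|{}_s\mathfrak B_m^{(k)}|$ such words.

*Proof.* Here $\nu=m\epsilon_1$. The paths in Theorem 1(B) have velocities $m(\pm\epsilon_j+d\delta)$ with $d\in\mathbb Z$. For odd $k$, after division by $m$, simple reflections give the chain

$$\cdots\prec-\epsilon_1\prec\dots\prec-\epsilon_r\prec\epsilon_r\prec\dots\prec\epsilon_1\prec-\epsilon_1+\delta\prec\cdots.$$

The covers from $-\epsilon_r$ to $\epsilon_r$ have label $2m$, and the others have label $m$. For even $k$ the order is the same, except that $-\epsilon_r+d\delta$ and $\epsilon_r+d\delta$ are incomparable, since their difference is $\alpha_r-\alpha_{r-1}$. All labels are then $m$.

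So corners occur at multiples of $1/m$, with one exception: for odd $k$ a path may turn from $-\epsilon_r$ to $\epsilon_r$ in the middle of an interval. Record such an interval by the letter $0$, and every other interval by its direction. Tightness says that $d$ increases by one at each rise $j\ge1$ and is otherwise constant.

The letter $0$ never violates dominance, because the last coordinate is at least $\frac12$ before it. The first letter is $1$ or $0$ for odd $k$, and $1$ or $\bar r$ for even $k$. The condition on $\iota$ says that $d$ starts at $0$ if $w_1=1$, and at $1$ otherwise. The charge is the sum of the $m$ values of $d$, which is the stated exponent. ∎

For example, take $k=4$, $n=m=3$ and $s=0$. The words are $1\bar1\bar2$, $1\bar2\bar1$, $\bar21\bar1$ and $\bar22\bar2$. They give

$$K^{B_3}_{(2,2,2),(1,1,1)}(q)=q^2+q^3+q^4+q^6,$$

which refines $|{}_0\mathfrak B^{(4)}_3|=4$.
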